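# Homotopy groups in polynomial space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a simply connected complex with $m$ simplices. We show that $\pi_n(X)$ can be computed in time $m^{n^{O(1)}}$, and that its localization at any given prime can be computed in polynomial space. In particular, the homotopy groups of spheres are computable in polynomial space. We also prove matching lower bounds: it is PSPACE-complete to decide whether $\pi_n(X)$ is finite, and to decide whether it has an element of a given prime order.

## 1. Introduction

Simpson [Si] asked how far the higher Seifert–Van Kampen theorem can be made effective. He obtained an algorithm for the homotopy groups of a finite simply connected complex, but no bound on its complexity. This paper determines the complexity of the underlying problem.

Throughout, $X$ is a simply connected finite simplicial set, for example a simplicial complex, with at most $m$ nondegenerate simplices, and $m,n\ge2$. Simple connectivity is a promise, and no certificate is needed. "Space" means work space; the output may be longer.

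### Previous results

Brown [Br1] proved that $\pi_n(X)$ is computable. Other algorithms come from the work of Kan and Curtis [Ka, Cu] and from effective homology [RS]. Allen [Al] analyzed Brown's algorithm for odd spheres and for spaces with finite homotopy groups.

The best general upper bound is due to Čadek, Krčál, Matoušek, Vokřínek and Wagner [Č1]: for each **fixed** $n$, the group $\pi_n(X)$ is computable in time polynomial in $m$. They do not estimate the dependence on $n$. To my knowledge, no singly exponential bound was known, even for spheres.

In the other direction, Anick [An2] proved that computing the rank of $\pi_n(X)$ is #P-hard when $n$ is part of the input; see [Č2] for simplicial complexes. With parameter $n$, the problem is W[1]-hard [Ma] and #W[2]-hard [BKSS].

### New results

**Theorem A.** *There is a deterministic algorithm that, given $X$ and $n$, outputs an integer $\rho$ and an integer matrix $R$ with*
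$$\pi_n(X)\cong \mathbb Z^\rho\oplus\operatorname{Tors}(\operatorname{coker}R).$$
*For an absolute constant $C$, it can be run in time $m^{n^C}$, and it can be run in space $(n\log m)^C$. For fixed $n$ it is an NC algorithm.*

**Corollary B.**

1. *The isomorphism type of $\pi_n(X)$ is computable in time $m^{n^{O(1)}}$.*
2. *Given a prime $p$, the isomorphism type of $\pi_n(X)\otimes\mathbb Z_{(p)}$ is computable in space $(n+\log m+\log p)^{O(1)}$.*
3. *The isomorphism types of $\pi_n(S^k)$, for $k\le n$, and of the stable stem $\pi_n^s$ are computable in space $n^{O(1)}$.*

The space bound is polylogarithmic in $m$. It therefore also gives polynomial space when $X$ is presented by its facets, as a clique complex, or as a finite topological space as in [FS].

**Theorem C.** *With $n$ in unary, the following problems about simply connected simplicial complexes are PSPACE-complete under polynomial-time many-one reductions.*

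1. *Given $X,n$: is $\pi_n(X)$ finite?*
2. *Given $X,n$ and an integer $K$: is $\operatorname{rank}\pi_n(X)>K$?*
3. *Given $X,n$ and a prime $p$: does $\pi_n(X)$ have an element of order $p$?*

*Hardness holds in dimension $6$ for (1) and (3), and in dimension $4$ for (2).*

I do not claim that the full list of invariant factors of a general $\pi_n(X)$ can be produced in polynomial space. What remains for that is the purely arithmetic task of putting the exponentially large matrix $R$ into Smith form.

### Method

The main difficulty is the torsion at primes $p\le n$. As in effective homology, we use a Whitehead tower and the perturbation lemma. Proceeding upwards in the usual way raises the cost to a power at every stage. Three ideas avoid this.

First, we work downwards from the top of the tower, pushing a homotopy-coherent coefficient system along one fibration at a time. Each push needs a single perturbation series of polynomial length. Second, all fibres are built from free abelian groups, so that every cochain involved is a polynomial. With suitable weights on the variables, these polynomials have arithmetic circuits of singly exponential size and degree. Third, the degree bound allows the circuits to be evaluated in polynomial space.

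Primes $p>n$ are handled all at once by the Lazard correspondence.

## 2. Computational tools

Put $N=n+1$. Only the $N$-skeleton matters, so assume $\dim X\le N$. After collapsing a spanning tree, $X$ is *reduced*: it has one vertex.

Call a quantity **short** if it is at most $N^{O(1)}$, and **small** if it is at most $m^{N^{O(1)}}$. A small quantity raised to a short power is small. All implied constants are absolute. In particular, they never depend on the position in an iteration.

A **step** applies one of a fixed finite list of logspace-uniform NC functions to a string of small length, padded if necessary. Examples are sorting, substitution in formulas, spanning trees, integer arithmetic, determinants, and linear algebra over $\mathbb Q$ [BCH, Be, Mu]. A small number of independent copies of a step also counts as a step.

A computation with a short number of steps takes small time. It can also be run in space $(N\log m)^{O(1)}$. Indeed, each step runs in space polylogarithmic in its input length [Bo], and bits of intermediate strings can be recomputed when needed. So Theorem A follows if we compute $\rho$ and $R$ in $N^{O(1)}$ steps.

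### Linear algebra at a prime

**Lemma 2.1.** *Given a prime $p$ and an integer matrix $B$ of rank $r$ with $e$ columns, the following are computable in NC.*

*(a) An integer $r\times e$ matrix $B^\natural$ with the same kernel as $B$, and a set $J$ of $r$ "pivot" columns on which $B^\natural$ is a scalar matrix with entry prime to $p$. The entries of $B^\natural$ are bounded by the largest absolute value of a minor of $B$. Some power of $p$ times each row of $B^\natural$ is an integer combination of rows of $B$.*

*(b) The isomorphism type of $(\operatorname{coker}B)\otimes\mathbb Z_{(p)}$.*

*Proof.* We use a variant of the weighting trick of [Mu]. For (a), discard rows until $B$ has $r$ independent rows. Let $\nu(B)$ be the least $p$-adic valuation of a maximal minor $\det B_J$, and write $\nu=\nu(B)$.

The sets $J$ attaining $\nu$ are the bases of a matroid: if $J_0$ is one of them, they are the column bases of $B_{J_0}^{-1}B$ modulo $p$. Hence a unique such set $J_*$ minimizes $w(J)=\sum_{i\in J}i$. By Cauchy–Binet,
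$$\det\big(B\operatorname{diag}(z,z^2,\dots,z^e)B^T\big)=\sum_J(\det B_J)^2z^{w(J)}.$$
The least valuation of a coefficient is therefore $2\nu$, and it is first attained in degree $w(J_*)$. A column lies in $J_*$ exactly when replacing it by zero makes that coefficient divisible by $p^{2\nu+1}$. This computes $\nu$ and $J_*$.

Put $B^\natural=p^{-\nu}\operatorname{adj}(B_{J_*})B$. The stated properties follow from Cramer's rule.

For (b), the order of $(\operatorname{coker}B)\otimes\mathbb Z/p^k$ is $p^{\nu([B\,|\,p^kI])}$. By Hadamard's bound, polynomially many values of $k$ determine the group. ∎

### Arithmetic circuits

Our circuits have binary sum and product gates. Their leaves are rational constants or variables, and each variable has a positive integer **weight**. The **formal degree** is $1$ at a constant and equals the weight at a variable. At a sum gate it is the maximum of the input degrees, and at a product gate it is their sum.

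For $\ell\in\mathbb Z$, write $\sum_u^\ell$ for $\sum_{u=0}^{\ell-1}$ if $\ell\ge0$, and for $-\sum_{u=\ell}^{-1}$ if $\ell<0$.

**Lemma 2.2.**

*(a) Replacing each variable of weight $w$ by a circuit of formal degree at most $2w$ at most doubles the formal degree. This applies to replacement by an affine form in variables of weight $w$.*

*(b) Let $\psi$ have formal degree at most $\Delta$. Let $u$ have weight $w\le\Delta$, and let $\ell$ be an integer affine form in other variables of weight $w$. Then $\sum_u^\ell\psi(u)$ has a circuit of formal degree at most $6\Delta$. It uses at most $\Delta+1$ copies of $\psi$, one copy of $\ell$, and $\Delta^{O(1)}$ further gates. The new constants have bit length $\Delta^{O(1)}$ and denominators dividing $(\Delta+1)!$.*

*(c) Suppose a circuit has no variables, $G$ gates, formal degree at most $D$ at every gate, and constants of absolute value at most $H\ge1$. Then all gate values have absolute value at most $(2^GH)^D$. If $\log D$ is short, and $G$ and the bit lengths of the constants are small, the circuit can be evaluated in a short number of steps.*

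*Proof.* Part (a) follows by induction on gates.

In (b), the degree of $\psi$ in $u$ is at most $d=\lfloor\Delta/w\rfloor$. Newton interpolation gives
$$\sum\nolimits_u^\ell\psi(u)=\sum_{v=0}^d\psi(v)\sum_{i=v}^d(-1)^{i-v}\binom iv\binom{\ell}{i+1}.$$
The right side has formal degree at most $\Delta+1+2w(d+1)\le6\Delta$.

For (c), order the gates so that inputs come first. By induction, the $i$th gate, if it has formal degree $d$, has absolute value at most $(2^iH)^d$. Its denominator divides the $d$th power of a common denominator of the constants. So all values have small bit length.

We evaluate by the method of degree doubling (compare [MRK]). Initially only the leaves are known. Call a product gate *blocked* if neither input is known. The unknown gates that are not blocked and do not depend on a blocked gate satisfy a unitriangular linear system with known coefficients. Solving it is one step. A product gate of formal degree less than $2^{i+1}$ has an input of formal degree less than $2^i$. Hence after $i$ rounds all gates of formal degree less than $2^i$ are known. ∎

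## 3. Eilenberg–Mac Lane spaces

### Contractions

Write $C(Y)$ for normalized integral chains, and $y[i..l]$ for the face of $y$ spanned by the vertices $i,\dots,l$. Tensor products of maps follow the Koszul sign rule.

A **contraction** $(f,g,h):C\Rightarrow E$ consists of chain maps $f:C\to E$ and $g:E\to C$ and a homotopy $h$, with
$$fg=1,\qquad gf-1=dh+hd,\qquad fh=0,\quad hg=0,\quad hh=0.$$
The last three *side conditions* can be enforced by replacing $h$ first by $(1-gf)h(1-gf)$ and then by $-hdh$. Contractions compose by the rule $(f_2f_1,\ g_1g_2,\ h_1+g_1h_2f_1)$.

**Perturbation lemma** [Sh, Gu]. *Suppose $d+\delta$ is another differential on $C$, and $\delta h$ is nilpotent in each degree. Put $\Sigma=\sum_{k\ge0}(\delta h)^k\delta$. Then $(f+f\Sigma h,\ g+h\Sigma g,\ h+h\Sigma h)$ is a contraction from $(C,d+\delta)$ to $(E,d+f\Sigma g)$.*

We also use the Eilenberg–Zilber contraction for an $r$-fold simplicial set. It goes from the chains on the diagonal to the total complex, normalized in every direction. Its maps are the Alexander–Whitney map $AW$, the shuffle map $\nabla$, and the natural homotopy given on the diagonal simplex $\iota$ of $(\Delta^q)^r$ by
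$$h(\iota)=\sum_{l=0}^q(-1)^l\,\iota[0..l]*\nabla AW(\iota[l..q]).\tag{3.1}$$
Here $*$ concatenates lists of vertices. The usual prism computation gives $dh+hd=\nabla AW-1$. The formula preserves degenerate chains, because a repeated vertex is repeated in either the front or the back factor. For $r=2$ this is the Eilenberg–Mac Lane homotopy, and it already satisfies the side conditions [EM, Sh; Fr, §3].

In degree $q$, the map $AW$ has at most $(r+q)^q$ terms and $\nabla$ has at most $q!$. So for small $r$ and short $q$, all three maps have a small number of terms.

### Formulas

We consider graded groups spanned by **symbols** $\langle\lambda;z\rangle$. The label $\lambda$ ranges over a finite set in each degree, and $z$ is an integer vector whose length depends on $\lambda$. Symbols are allowed to be zero.

For example, let $K$ be a simplicial abelian group whose terms are free with given finite bases. Then $C(K)$ has one label in each degree, and $z$ is a simplex, possibly degenerate. A based complex of finite type has one label for each basis element, and $z$ is empty.

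A **formula** for a homomorphism expresses the image of $\langle\lambda;z\rangle$, for all $z$ at once, as a sum of terms
$$\pm\sum\nolimits_{u_1}^{\ell_1}\cdots\sum\nolimits_{u_k}^{\ell_k}\ \langle\lambda';\Lambda(z,u)\rangle .$$
Here $\Lambda$ is an integer affine map, and $\ell_i$ is an integer affine form in $z,u_1,\dots,u_{i-1}$. The *depth* is the largest $k$ that occurs.

A formula is **good** if, in degrees at most $N+1$, it has small length and short depth and can be written down in a short number of steps. Under composition and tensor product, numbers of terms multiply and depths add. Bit lengths of coefficients add, up to the logarithm of the number of variables. Thus a composite or tensor product of a short number of uniformly good formulas is good, and so is a sum of a small number of them.

### A model of $K(\mathbb Z,j)$

Let $S^i=\Delta^i/\partial\Delta^i$. For $j\ge1$, put
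$$A_j=\tilde{\mathbb Z}[S^1]\otimes\tilde{\mathbb Z}[S^{j-1}].$$
This is a reduced simplicial abelian group of type $K(\mathbb Z,j)$.

**Proposition 3.1.** *For $1\le j\le N$ there is a based complex $E(j)$ of finite type with the following properties.*

- *$E(j)_0=\mathbb Z$, and $E(j)_q=0$ for $0<q<j$.*
- *$E(j)$ has at most $2^{2N^2}$ basis elements of degree at most $N$.*
- *For every small $r$ there is a contraction $C(A_j^r)\Rightarrow E(j)^{\otimes r}$ with good formulas.*

*Proof.* **The circle.** We use the contraction of [EM] for $A_1=B\mathbb Z$. Let $E(1)$ have basis $1,e$, with $|e|=1$ and zero differential. Let $f$ and $g$ be the identity in degree $0$. Put $f[a]=\sum_u^a e$ and $g(e)=[1]$, and let $f=0$ in degrees above $1$. For $q\ge1$, put
$$h[a_1|\cdots|a_q]=(-1)^{q+1}\sum\nolimits_u^{a_q}\,[a_1|\cdots|a_{q-1}|u|1].$$
The last two faces telescope, which gives $dh+hd=gf-1$.

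**Powers.** Suppose $K$ is reduced and $C(K)\Rightarrow E$ has good formulas, with $E_0=\mathbb Z$. Compose the Eilenberg–Zilber contraction $C(K^r)\Rightarrow C(K)^{\otimes r}$ with
$$\Big(f^{\otimes r},\ \ g^{\otimes r},\ \ \sum_{i=1}^r(gf)^{\otimes(i-1)}\otimes h\otimes1^{\otimes(r-i)}\Big),$$
enforcing the side conditions as above. In degree $q$, at most $q$ tensor factors have positive degree. On the other factors, $f$ and $g$ are the identity and $h$ is zero. So the formulas are good whenever $r$ is small.

These contractions commute with order-preserving coordinate inclusions $K^r\to K^{r'}$. For the tensor formulas this is immediate. For $AW$, $\nabla$ and (3.1), it holds because all terms that assign positive degree to an inserted trivial factor vanish.

**General $j$.** Let $G_a=\tilde{\mathbb Z}[S^{j-1}]_a$. Its basis consists of the surjections $[a]\to[j-1]$, which we order lexicographically. Degeneracies are then order-preserving coordinate inclusions.

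The simplicial set $A_j$ is the diagonal of $(a,b)\mapsto(BG_a)_b$. So $C(A_j)$ contracts to the total complex with columns
$$C(BG_a)\Big/\sum_i s_iC(BG_{a-1}).$$
The first two parts give contractions $C(BG_a)\Rightarrow\bigwedge^*G_a$ that commute with the $s_i$. They therefore pass to these quotients.

Perturb their direct sum by the horizontal differential. This differential lowers $a$, so the perturbation series has short length. We get a contraction $C(A_j)\Rightarrow E(j)$ with good formulas. The basis of $E(j)$ consists of the monomials in $\bigwedge^bG_a$ that are not in the image of a degeneracy, placed in degree $a+b$.

A basis element of positive degree has $b\ge1$ and $a\ge j-1$. Since $\operatorname{rank}G_a\le2^a$, there are at most $(N+1)^22^{N^2}\le2^{2N^2}$ basis elements of degree at most $N$. Now take powers once more. ∎

## 4. Pushing coefficients down a fibration

### A model of the homotopy fibre

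Let $Y$ be reduced, and let $c$ be a normalized $(j+1)$-cocycle on $Y$ with values in $\mathbb Z^r$, where $j\ge1$. For $y\in Y_q$, let $c(y)\in Z^{j+1}(\Delta^q;\mathbb Z^r)$ be its pullback along $y$.

For a normalized cocycle $\gamma$ on $\Delta^q$, put
$$(\sigma\gamma)(i_0,\dots,i_j)=(-1)^{j+1}\gamma(i_0,\dots,i_j,q).$$
The coboundary of $\sigma\gamma$ is $\gamma$. Moreover, $\sigma$ commutes with every simplicial operator that preserves the last vertex.

Identify $Z^j(\Delta^\bullet;\mathbb Z)$ with $\tilde{\mathbb Z}[S^j]$. Map it to $A_j$ by sending the generator to the shuffle product of the two generators, all of whose faces vanish. This homomorphism $\eta$ is a weak equivalence by the Künneth theorem. Its matrices in the relevant degrees are found by linear algebra of size $2^{O(N)}$.

Define $Y_c$ by $(Y_c)_q=Y_q\times(A_j^r)_q$ and
$$\theta^*(y,a)=\Big(\theta^*y,\ \ \theta^*a+\eta\big(\theta^*\sigma c(y)-\sigma\theta^*c(y)\big)\Big).\tag{4.1}$$

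This is the homotopy fibre of $c:Y\to K(\mathbb Z^r,j+1)$. To see this, make the same construction with $Z^j(\Delta^\bullet;\mathbb Z^r)$ in place of $A_j^r$. The map $(y,a)\mapsto(y,\sigma c(y)+a)$ identifies the result with the pullback of the standard path fibration $C^j(\Delta^\bullet;\mathbb Z^r)\to Z^{j+1}(\Delta^\bullet;\mathbb Z^r)$. Then $\eta$ induces a map of principal fibrations that is an equivalence on fibres.

The simplicial set $Y_c$ is reduced. Among its face and degeneracy maps, only the last face differs from that of $Y\times A_j^r$.

### Twistings

Let $V$ be a nonnegatively graded free abelian group with a finite basis in each degree. Then $C(Y)\otimes V$ is a left $C(Y)$-comodule. A **twisting** on $Y$ is a differential that makes it a differential graded comodule.

Applying the counit $\varepsilon$ shows that every such differential has the form
$$y\otimes v\longmapsto\partial y\otimes v+\sum_{i=0}^q(-1)^i\,y[0..i]\otimes t(y[i..q])\,v\qquad(y\in Y_q).\tag{4.2}$$
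Here $t(y)v$ is obtained by applying the differential to $y\otimes v$, followed by $\varepsilon\otimes1$. So $t(y)$ is an endomorphism of $V$ of degree $q-1$. It is a twisting cochain in the sense of [Br2].

Write $C(Y)\otimes_tV$ for this complex. Since $Y$ is reduced, the term $i=q$ of (4.2) comes from a single differential $d_V=t(*)$ on $V$. The *total degree* of the matrix entry $t(y)_{v'v}$ is $\dim y+|v|$.

A **potential of slope $\kappa$** is an integer function $\varphi$ on the basis of $V$ such that:

- $0\le\varphi(v)\le\kappa|v|$;
- if $\dim y\ge1$, then $t(y)v$ is a combination of basis elements of strictly larger potential than $v$.

**Proposition 4.1.** *Let $(V,t)$ be a twisting on $Y_c$ with a potential of slope $\kappa$, and put $V'=E(j)^{\otimes r}\otimes V$. There is a twisting $(V',t')$ on $Y$ with a potential of slope $\kappa+1$, and a chain homotopy equivalence*
$$F:C(Y_c)\otimes_tV\longrightarrow C(Y)\otimes_{t'}V'.$$

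*Suppose that $\kappa\le2N$, and that $r$ and the rank of $V_{\le N}$ are small. Write $\gamma=c(y)$. Then each entry of $t'(y)$ of total degree at most $N$ is a sum of terms*
$$\pm\sum\nolimits_{u_1}^{\ell_1}\cdots\sum\nolimits_{u_k}^{\ell_k}\ \prod_{\nu=1}^{k'}t(\theta_\nu^*y,\Lambda_\nu)_{v'_\nu v_\nu},\tag{4.3}$$
*where the $\ell_i$ and $\Lambda_\nu$ are integer affine in $(\gamma,u)$. In degrees less than $N$, the element $F((y,a)\otimes v)$ is a sum of terms*
$$\pm\sum\nolimits_{u_1}^{\ell_1}\cdots\sum\nolimits_{u_k}^{\ell_k}\ \prod_{\nu=1}^{k'}t(\theta_\nu^*y,\Lambda_\nu)_{v'_\nu v_\nu}\ \cdot\ \theta^*y\otimes v',\tag{4.4}$$
*where the $\ell_i$ and $\Lambda_\nu$ are integer affine in $(a,\gamma,u)$, and $v'$ is a basis element of $V'$.*

*In both cases $k$ and $k'$ are short, and only entries of $t$ of total degree at most $N$ occur. The lists of terms have small length and can be written down in a short number of steps. They depend on $y$ only through its dimension, and they do not depend on the values of $c$ or $t$.*

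*Proof.* **The unperturbed contraction.** Compose the two-factor Eilenberg–Zilber contraction with Proposition 3.1, and tensor with $(V,d_V)$. This gives
$$(f,g,h):\ C(Y\times A_j^r)\otimes V\ \Rightarrow\ C(Y)\otimes V'.$$
The source is a left $C(Y)$-comodule under $(y,a)\mapsto\sum_i y[0..i]\otimes(y,a)[i..q]$.

All three maps are comodule maps. For $AW$ and $\nabla$ this is immediate from their formulas, and for maps that act only on the fibre factor it is clear. For the homotopy (3.1), it is [Fr, Proposition 3.1(A₁)] composed with the diagonal of $Y$. It can also be seen directly. In the $l$th term of (3.1), the vertices $l$ and $l+1$ have the same $Y$-coordinate. So only front faces of dimension at most $l$ contribute to the coaction.

**The perturbation.** Degeneracies and back faces in $Y_c$ are untwisted. Hence $C(Y_c)\otimes_tV$ is the same graded comodule as the source above. Its differential is $d+\delta$, where $\delta=\delta_c+\delta_t$. Here $\delta_c$ is the correction to the last face, and $\delta_t$ consists of the terms $i<q$ of (4.2) for $Y_c$. Being the difference of two comodule differentials, $\delta$ is a comodule map.

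Let $\bar y$ be the nondegenerate simplex of which $y$ is a degeneracy. Filter by the integer
$$\varphi(v)-\dim\bar y$$
attached to $(y,a)\otimes v$. The homotopy $h$ does not decrease it, because $h$ fixes $v$ and only applies simplicial operators to $y$. The map $\delta_t$ increases it, by the definition of a potential.

The map $\delta_c$ also increases it. Indeed, if $y\in Y_q$ is in the image of $s_{q-1}$, then the correction to the last face vanishes, since $s_{q-1}$ is untwisted and $d_qs_{q-1}=1$. Otherwise $\dim\overline{d_qy}<\dim\bar y$.

So $\delta h$ is nilpotent in every degree. In degrees at most $N$, the filtering integer lies between $-N$ and $\kappa N$. In that range $\Sigma=\sum_k(\delta h)^k\delta$ has at most $(\kappa+1)N$ nonzero summands.

The perturbation lemma gives the equivalence $F=f+f\Sigma h$ and the differential $d+f\Sigma g=f(d+\Sigma)g$ on $C(Y)\otimes V'$. Since $f\Sigma g$ is a comodule map, this differential is a twisting $t'$.

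**The new potential.** Put $\varphi'(e\otimes v)=\varphi(v)+|e|+|v|$, which is at most $(\kappa+1)|e\otimes v|$. If $q=\dim y\ge1$, then
$$t'(y)=(\varepsilon\otimes1)f\Sigma g\,(y\otimes-),$$
and this raises $|e|+|v|$ by $q-1$. Expand $\Sigma$ in $\delta_c$ and $\delta_t$.

A summand containing $\delta_t$ strictly raises $\varphi(v)$. A summand containing only $\delta_c$ fixes $v$, so it raises $\varphi'$ if $q\ge2$. If $q=1$, such a summand is zero, because $c$ has degree at least $2$ and so vanishes on the $1$-skeleton. Thus $\varphi'$ is a potential.

**The formulas.** Fix $y$. Every simplex of $Y$ that arises in evaluating $f(d+\Sigma)g$ or $f+f\Sigma h$ over $y$ has the form $\theta^*y$. Treat $\theta$ and the basis elements of $V$ and $V'$ as parts of the label, and carry $\gamma$ along as extra coordinates.

Then $f$, $g$ and $h$ have good formulas. So does $\delta_c$, because (4.1) is linear in $(a,\gamma)$. The same holds for $d$ and $\delta_t$, except that a term may carry one factor $t(\theta^*y,\Lambda)_{v'v}$. We compose only a short number of these maps, and we stay in degrees at most $N$. This gives (4.3) and (4.4). ∎

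## 5. The algorithm at a small prime

**Theorem 5.1.** *For a prime $p\le n$, the isomorphism type of $\pi_n(X)\otimes\mathbb Z_{(p)}$ is computable in a short number of steps.*

### 5.1 The tower

We construct $Y_0=X$ and $Y_i=(Y_{i-1})_{c_i}$, where $c_i$ has degree $j_i+1$ and values in $\mathbb Z^{r_i}$.

Suppose $Y_0,\dots,Y_s$ have been constructed. Start with $V_s=\mathbb Z$ and $t_s=0$ on $Y_s$, and apply Proposition 4.1 $s$ times. This gives twistings $(V_i,t_i)$ on $Y_i$, with potentials of slope $s-i$, and equivalences
$$C(Y_s)\xrightarrow{F_s}C(Y_{s-1})\otimes_{t_{s-1}}V_{s-1}\longrightarrow\cdots\xrightarrow{F_1}C(X)\otimes_{t_0}V_0=:E^s.$$
Put $\Phi_i=F_1\cdots F_i$. All these objects are recomputed for each $s$. As a graded group,
$$E^s=C(X)\otimes\bigotimes_{i=1}^sE(j_i)^{\otimes r_i}.\tag{5.1}$$
The next cocycle will be $c_{s+1}=M_{s+1}\Phi_s$, where the integer matrix $M_{s+1}$ is a cocycle on $E^s$.

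Each $Y_s$ is connected and nilpotent. Localization at $p$ therefore localizes its homotopy and homology groups and preserves our fibre sequences [HMR]. In the rest of this subsection, spaces and groups are understood to be localized at $p$, although all chosen matrices are integral.

There is one **round** for each $k=2,\dots,n-1$, and each round adds two stages. At the start of round $k$, the space $Y_s$ is $(k-1)$-connected and $\pi_iY_s\cong\pi_iX$ for $i\ge k$. Put $e_k=\operatorname{rank}E^s_k$.

**First stage: make $\pi_k$ free.** Let $B\subset Z\subset E^s_k$ be the boundaries and the cycles, so that $Z/B=\pi_kY_s$. Take $M_{s+1}=(d_{k+1})^\natural$. This map is onto and has the same kernel as $d_{k+1}$. Up to an isomorphism of the target, it is therefore the cocycle $d:E^s_{k+1}\to B$.

A retraction $E^s_k\to Z$ lifts a cocycle that represents the fundamental class in $H^k(Y_s;Z/B)$. The coboundary of this retraction is $d$. So $c_{s+1}$ represents, up to sign, the Bockstein of the fundamental class for $0\to B\to Z\to Z/B\to0$.

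It follows that $Y_{s+1}$ is the homotopy pullback of $K(Z,k)\to K(Z/B,k)$ to $Y_s$. Thus $\pi_kY_{s+1}\cong Z$, and the other homotopy groups are unchanged.

**Second stage: kill $\pi_k$.** Let $B'\subset Z'\subset E^{s+1}_k$ be the boundaries and the cycles. Let $L$ be the span of the pivot basis vectors that Lemma 2.1 gives for $d_k$. Then $E^{s+1}_k=Z'\oplus L$. Since $Z'/B'\cong Z$ is free, $B'\oplus L$ is a direct summand.

By Cramer's rule, find an integer matrix $W$ whose rational kernel is spanned by $B'$ and $L$. Take $M_{s+2}=W^\natural$. This map is onto with kernel $B'\oplus L$. So it is a cocycle, and it induces an isomorphism on $H_k$. Thus $Y_{s+2}$ is $k$-connected, with the same higher homotopy groups.

The two stages of round $k$ have $j=k$ and $j=k-1$, and both have $r\le e_k$. At the end $s=2(n-2)$, and the Hurewicz theorem gives
$$\pi_n(X)\otimes\mathbb Z_{(p)}\cong H_n(E^s)\otimes\mathbb Z_{(p)}.\tag{5.2}$$
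We have used differentials only in degrees at most $N$, and the maps $\Phi_s$ only in degrees less than $N$.

### 5.2 The ranks are small

**Lemma 5.2.** *Put $\Theta=m2^{4N^3}$. Then $e_k\le\Theta^{(k-1)^2}$, and every $E^s_{\le N}$ has rank at most $\Theta^{1+N^2}$.*

*Proof.* A basis element of (5.1) of degree at most $d\le N$ is determined by a nondegenerate simplex of $X$ and by the list of its other factors of positive degree. If these factors come from rounds $k_1,\dots,k_l$, then Proposition 3.1 gives $\sum_a(k_a-1)\le d$.

There are at most $2^d$ such sequences. The $a$th factor can be chosen in at most $2e_{k_a}2^{2N^2}$ ways. So the number of basis elements is at most
$$\Theta\cdot\max\prod_ae_{k_a}.$$

To bound $e_k$, take $d=k$ and note that every $k_a\le k-1$. Then
$$\sum_a(k_a-1)^2\le(k-2)k=(k-1)^2-1,$$
and the first claim follows by induction. For the second, take $d=N$ and use $\sum_a(k_a-1)^2\le N^2$. ∎

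So the quantitative part of Proposition 4.1 applies with the same bounds at every stage.

### 5.3 The circuits are small

A simplex $y$ of $Y_i$ is a tuple $(x,a_1,\dots,a_i)$. For $1\le l\le i$, define its **coordinates of level $l$** to be the entries of $a_l$ together with the entries of
$$\gamma_l=c_l(x,a_1,\dots,a_{l-1}).$$
These coordinates are redundant. Their advantage is that, by (4.1), the level-$l$ coordinates of $\theta^*y$ are integer linear forms in the level-$l$ coordinates of $y$.

We represent a function on the $q$-simplices of $Y_i$ by one circuit for each $x\in X_q$. For $q\le N$ there are at most $m2^N$ such $x$. The variables of the circuit are the coordinates, and it need only be correct on the coordinates of actual simplices.

All variables of level $l$ have the same weight $w_l$. **We choose $w_l$ when the circuits for $c_l$ have been built, and take it to be our current bound on all formal degrees and all earlier weights.** The circuits for $c_l$ involve only levels below $l$, so this is not circular.

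**Lemma 5.3.** *In the degree ranges above, all entries of all $t_i$, $\Phi_i$ and $c_i$ have circuits with at most $G$ gates and formal degree at most $D$, where $G$ is small and $D=2^{N^{O(1)}}$. These bounds do not depend on the entries of the matrices $M_l$. Each constant is either such an entry or a rational number of small bit length.*

*Proof.* For each $s$, we build circuits in the order
$$t_{s-1},\ \dots,\ t_0,\qquad\Phi_1,\ \dots,\ \Phi_s,\qquad c_{s+1},$$
starting from the constant functions $t_s=0$ and $\Phi_0=1$. Call each item of this list a *pass*. There are $O(N^2)$ passes in all.

It suffices to show that a pass multiplies the current bound on formal degrees by at most $P=2^{N^{O(1)}}$, and multiplies the current bound on gates by a small factor $Q$, with $P$ and $Q$ independent of the pass. Then we may take $D=P^{O(N^2)}$ and $G=Q^{O(N^2)}$.

To build an entry of $t_{i-1}(y)$, use (4.3). At first, treat $\gamma=c_i(y)$ and the summation variables $u$ as variables of weight $w_i$. Proceed as follows.

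1. Consider the simplex $(\theta_\nu^*y,\Lambda_\nu)$ of $Y_i$. For $l<i$, its level-$l$ coordinates are linear in those of $y$. Its level-$i$ coordinates are $\Lambda_\nu$ and $\theta_\nu^*\gamma$, which are affine in $(\gamma,u)$. Substitute these forms into the circuits for $t_i$. By Lemma 2.2(a), this at most doubles the formal degree. The result is correct for every integer vector $u$, since every value of $\Lambda_\nu$ gives an actual simplex.
2. Multiply the $k'$ factors.
3. Eliminate the $k$ sums, innermost first, by Lemma 2.2(b).
4. Add the terms.
5. Each entry of $\gamma$ is the value of $c_i$ on a face of $y$. By the choice of $w_i$, it has a circuit of formal degree at most $2w_i$ in the coordinates of $y$. Substitute these circuits. This again at most doubles the formal degree.

The bound on formal degrees grows by a factor of at most $4(k'+1)6^k$. Since $k$ and $k'$ are short, this gives $P$, and hence $D$.

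The number of copies of earlier circuits used in (1)–(4) is at most the number of terms times $k'(D+1)^k$, which is small. Operation (5) uses a small number of further copies, and the number of additional gates is small. This gives $Q$.

For $\Phi_i=\Phi_{i-1}F_i$, use (4.4) in the same way. Each term has one extra factor, an entry of $\Phi_{i-1}(\theta^*y\otimes v')$, and operation (5) is omitted. Finally, $c_{s+1}=M_{s+1}\Phi_s$ is a linear combination of a small number of circuits. ∎

### 5.4 Proof of Theorem 5.1

It remains to bound the entries of the $M_l$. Let $b_s\ge1$ bound the bit lengths of the entries of $M_1,\dots,M_s$ and of all constants in Lemma 5.3 that are not entries of these matrices. We may take $b_0$ to be small.

The circuits for $t_0$ have no variables. By Lemma 2.2(c) and (4.2), the entries of the differential of $E^s$ are integers of bit length $O(D(G+b_s)+N)$. The entries of $M_{s+1}$ are bounded by taking minors, at most twice, of matrices of small dimensions. Hadamard's inequality therefore gives $b_{s+1}\le Q'b_s$, where $Q'$ is small and independent of $s$. Since $s\le2N$, every $b_s$ is small.

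So all data have small length. Each pass consists of writing down the formulas of Proposition 4.1, followed by a short number of rounds of copying and substitution. Evaluating $t_0$ takes a short number of steps by Lemma 2.2(c), and computing $M_{s+1}$ takes a bounded number by Lemma 2.1.

Finally, $H_n(E^s)$ has the same torsion as $\operatorname{coker}d_{n+1}$, and its rank is found over $\mathbb Q$. Lemma 2.1(b) and (5.2) finish the proof. ∎

## 6. Large primes and the proof of Theorem A

This section uses classical ideas, in the spirit of tame homotopy theory [Dw]. Let $L_k(B)$ be the weight-$k$ part of the free Lie ring on $B$.

**Lemma 6.1.** *Let $B$ be a connected simplicial free abelian group and $p$ a prime. Then $\pi_iL_k(B)\otimes\mathbb Z_{(p)}=0$ for $i<\min(k,p)$.*

*Proof.* Localize at $p$. Say that a simplicial module *starts at* $b$ if its homotopy groups vanish below degree $b$. Suppose a simplicial free module $P$ starts at $b\ge1$. Then $\bigwedge^tP$ starts at $t$, by décalage [Il, I.4.3.2]. If $t<p$, it starts at $tb$, since it is a summand of $P^{\otimes t}$.

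We use induction on $k$; the case $k=1$ is the hypothesis. The enveloping algebra of the free Lie ring $L$ is a tensor algebra. So for $k\ge2$ the weight-$k$ part of the Chevalley–Eilenberg complex is exact:
$$0\to(\textstyle\bigwedge^kL)_k\to\cdots\to(\bigwedge^2L)_k\to L_k\to0.$$
Every term other than $L_k$ is a sum of products $\bigotimes_{i<k}\bigwedge^{t_i}L_i$ with $\sum_i it_i=k$. By induction, such a product starts at $\sum_i\min(it_i,p)\ge\min(k,p)$. Hence $L_k$ starts at $\min(k,p)$. ∎

**Proposition 6.2.** *In a short number of steps one can compute an integer matrix $R_0$ such that $\operatorname{coker}R_0$ and $\pi_n(X)$ have isomorphic $p$-primary torsion for every prime $p>n$.*

*Proof.* Put $\mathcal O=\mathbb Z[1/n!]$. Let $G$ be Kan's loop group of $X$ [Ka], so that $\pi_{n-1}G=\pi_nX$. The group $G_q$ is free on a subset of $X_{q+1}$, and each face of a generator is a word of length at most two.

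Let $\Gamma_k$ be the lower central series of $G$. Then $\Gamma_k/\Gamma_{k+1}=L_k(G_{\rm ab})$. Since $X$ is simply connected, $G$ is connected, and Curtis's theorem [Cu] says that the connectivity of $\Gamma_k$ tends to infinity. By Lemma 6.1, the layers with $k>n$ have no homotopy in degrees at most $n$ after tensoring with $\mathcal O$. Hence
$$\pi_n(X)\otimes\mathcal O\cong\pi_{n-1}(G/\Gamma_{n+1})\otimes\mathcal O.$$

Let $\mathfrak g_q$ be the free nilpotent Lie $\mathcal O$-algebra of class $n$ on the generators of $G_q$. Through weight $n$, the Baker–Campbell–Hausdorff series is defined over $\mathcal O$ [La]. It makes $\mathfrak g_q$ a group and gives a homomorphism $G_q/\Gamma_{n+1}\to\mathfrak g_q$.

Make $\mathfrak g$ a simplicial Lie algebra by letting $\theta^*$ send a generator $x$ to the image of the word $\theta^*x$. On each layer, the map $G/\Gamma_{n+1}\to\mathfrak g$ is $L_k(G_{\rm ab})\to L_k(G_{\rm ab})\otimes\mathcal O$. By the five lemma, $\pi_n(X)\otimes\mathcal O\cong\pi_{n-1}\mathfrak g$.

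This last group depends only on the pointed simplicial set $\mathfrak g$. We may therefore compute it from the additive structure, as the homology of the complex $(\mathfrak g_*,\ \partial=\sum(-1)^id_i)$. Its torsion is that of the cokernel of $\partial:\mathfrak g_n\to\mathfrak g_{n-1}$.

Embed these two modules in their tensor algebras over $\mathbb Q$, truncated above weight $n$. These have small dimension. The matrix of $\partial$ in the Lyndon bases is found by a short number of rounds of multiplication there, followed by solving linear systems. Clear its denominators, which are units of $\mathcal O$, to obtain $R_0$. ∎

**Proof of Theorem A.** For each prime $p\le n$, form $(R_0^T)^\natural$ at $p$ and adjoin its rows to $R_0$ as new columns. By Lemma 2.1(a), these vectors have $p$-power order in $\operatorname{coker}R_0$. Over $\mathbb Z_{(p)}$ they span the saturation of the image of $R_0$. So they generate exactly the $p$-primary torsion of the cokernel.

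The cokernel of the enlarged matrix therefore has no torsion at primes $p\le n$, and has the correct torsion at all other primes. Theorem 5.1 supplies $\rho$ and the cyclic $p$-primary summands of $\pi_n(X)$ for $p\le n$. Add a diagonal block containing the orders of these summands to obtain $R$. The total number of steps is short. ∎

**Proof of Corollary B.** For (1), apply a polynomial-time Smith form algorithm [KB] to $R$. For (2), apply Lemma 2.1(b). For (3), we may assume $k\ge2$ and take $X=\Delta^k/\partial\Delta^k$, so that $m=2$. By Serre [Se], $p$-torsion in $\pi_n(S^k)$ requires $2p-3\le n-k$. So only primes $p\le n$ occur. Finally, $\pi_n^s=\pi_{2n+2}(S^{n+2})$. ∎

## 7. Hardness

The three problems of Theorem C lie in PSPACE by Corollary B(2). For hardness we follow Anick's idea [An1, An2] of encoding a computation in the quadratic relations of a loop space homology algebra. We encode the configuration graph of a space-bounded machine.

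### 7.1 A graph with a cycle

Fix a deterministic polynomial-space machine and an input. Encode its configurations by $\lambda$ bits, and let $c_0$ be the initial one. Consider the following loop, which acts on a configuration $c$ and a $\lambda$-bit counter $T$:

> If $c$ is accepting, set $(c,T):=(c_0,0)$. Otherwise, if $T=2^\lambda-1$, halt. Otherwise set $(c,T):=(\operatorname{next}(c),T+1)$. Repeat.

If the machine accepts, the run from $(c_0,0)$ is infinite. If it does not, every run halts, whatever its starting values, after at most one reset.

Write the loop body as a straight-line program of polynomial length on $\ell$ bits. Use the instructions "$x_i:=\neg(x_j\wedge x_k)$" and "halt if $x_i=1$", and write scratch bits before reading them.

Execute each instruction by a head that sits between the cells of a tape. The head makes $\ell$ moves to the right, reading the arguments, and then $\ell$ moves to the left, writing the result. Its state records the instruction, the position within the round trip, and two bits. So the set $Q$ of states has polynomial size.

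A configuration of this device is a triple $(u,q,v)$, where $u$ and $v$ are binary words and $q\in Q$. Each **rule** is a move, in one specified direction, between
$$(u\alpha,\ q,\ v)\quad\text{and}\quad(u,\ q',\ \beta v).\tag{7.1}$$
Here the bits $\alpha,\beta$ and the states $q\ne q'$ are fixed, and $u,v$ are arbitrary.

Let $\mathcal G_k$ be the graph of configurations with $|u|+|v|=k$. Every vertex has out-degree at most one. So the first Betti number $b_1(\mathcal G_k)$ is positive exactly when there is a directed cycle.

A directed cycle runs through the whole loop body, and so contains $\ell$ consecutive right moves. This is impossible for $k<\ell$. For $k=\ell$, it forces each round trip to start at the left end, so the cycle is an infinite run of the program. Put $b=b_1(\mathcal G_\ell)$. We have shown:
$$b_1(\mathcal G_k)=0\ \text{ for }k<\ell,\qquad b>0\iff\text{the machine accepts}.$$

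### 7.2 The space

Let $e\in\{2,3\}$. Take a wedge of $g=4+|Q|$ spheres $S^e$, named $x_0,x_1,y_0,y_1$ and $w_q$ for $q\in Q$. Attach $2e$-cells along the four Whitehead products $[x_\alpha,y_\beta]$. For each rule (7.1), attach one further $2e$-cell along
$$[x_\alpha,w_q]-[y_\beta,w_{q'}].\tag{7.2}$$
Call the result $X$, and let $r$ be the number of $2e$-cells.

Only two types of attaching map occur. Fix triangulations of their mapping cones in which the wedge is a full subcomplex made of copies of one triangulated sphere. Gluing copies of these gives, in polynomial time, an $(e-1)$-connected simplicial complex of dimension $2e$ that models $X$.

Work over a field, and put $d=\ell+1$. By Adams–Hilton [AH], $H_*(\Omega X)$ is the homology of a tensor algebra $\mathcal T=T(W\oplus W')$. The spheres form a basis of $W$, in degree $e-1$. The top cells form a basis of $W'$, in degree $2e-1$. The differential sends each top cell to the corresponding combination of graded commutators.

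Give $W$ weight $1$ and $W'$ weight $2$. Let $H_{w,i}$ be the homology in weight $w$ with $i$ letters from $W'$. It lies in degree $(e-1)w+i$. Put $U=H_{*,0}$. We write $U(z)$ for its Hilbert series by weight, and similarly for other weighted spaces.

**Lemma 7.1.** $U(z)^{-1}=1-gz+rz^2-bz^d+O(z^{d+1})$.

*Proof.* Let $U_0=T(x_0,x_1)\otimes T(y_0,y_1)$. Let $M$ be the $U_0$-module with generators $w_q$ and one relation $x_\alpha w_q=y_\beta w_{q'}$ for each rule.

Form the smash product of $T(M)$ with $U_0$, where the $x_\alpha$ and $y_\beta$ act by graded derivations. An algebra map out of it is a map out of $U_0$ together with a map out of $M$ that turns the action into commutators. This is also the universal property of $U$. So $U\cong T(M)\otimes U_0$ as weighted vector spaces, and
$$U(z)^{-1}=(1-2z)^2(1-M(z)).$$

The free $U_0$-module on the $w_q$ has a basis indexed by configurations. The configuration $(u,q,v)$ corresponds to $x_uy_{\bar v}w_q$, where $\bar v$ is the reverse of $v$. If $e=2$, multiply this basis element by $(-1)^{|v|(|v|-1)/2}$. The relations of $M$ then say exactly that the two ends of every edge are equal.

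So $\dim M_{k+1}$ is the number of components of $\mathcal G_k$. That number is the number of vertices, minus the number of edges, plus $b_1(\mathcal G_k)$. There are $r-4$ rules, so
$$M(z)=\frac{|Q|z-(r-4)z^2}{(1-2z)^2}+bz^d+O(z^{d+1}).$$
Substituting gives the claim. ∎

**Lemma 7.2.** *$H_{w,i}=0$ for $w<d$ and $i>0$, and $\dim H_{d,1}=b$.*

*Proof.* Sorting nonempty words by their last letter gives a short exact sequence of complexes
$$0\to\mathcal T\otimes W\to\mathcal T_+\to\mathcal T\otimes W'\to0.$$
Let $w\ge1$, and suppose that $H_{w',i}=0$ for all $w'<w$ and $i>0$. The long exact sequence gives $H_{w,i}=0$ for $i\ge2$, together with an exact sequence
$$0\to H_{w,1}\to U_{w-2}\otimes W'\to U_{w-1}\otimes W\to U_w\to0.$$
So $\dim H_{w,1}$ is the coefficient of $z^w$ in $U(z)(1-gz+rz^2)$. By Lemma 7.1 this series is $1+bz^d+O(z^{d+1})$. Now use induction on $w$. ∎

### 7.3 Proof of Theorem C

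Put $\rho_i=\operatorname{rank}\pi_{i+1}(X)$. By Milnor–Moore [MM], the rational Poincaré series of $\Omega X$ is
$$\prod_{i\text{ odd}}(1+z^i)^{\rho_i}\prod_{i\text{ even}}(1-z^i)^{-\rho_i}.\tag{7.3}$$

**(1)** Take $e=3$. By Lemma 7.2, the rational homology of $\Omega X$ vanishes in odd degrees below $2d+1$, and it has dimension $b$ in degree $2d+1$. By (7.3), $\operatorname{rank}\pi_{2d+2}(X)=b$. So $\pi_{2d+2}(X)$ is finite exactly when the machine does not accept. This suffices, since PSPACE is closed under complement.

**(2)** Take $e=2$. By Lemmas 7.1 and 7.2, the series (7.3) equals
$$(1-gz+rz^2)^{-1}+bz^d+O(z^{d+1}).$$
Factor $(1-gz+rz^2)^{-1}$ formally in the shape (7.3), and let $K$ be the $d$th exponent. It can be computed in polynomial time. Then $\operatorname{rank}\pi_{d+1}(X)=K+b$, which exceeds $K$ exactly when the machine accepts.

**(3)** Take $e=3$ and $n=2d+1$, and choose a prime $p$ with $n<p\le2n$. In (7.2), multiply the bracket belonging to the target of the move by $p+1$. The attaching map is now a pinch map onto $p+2$ spheres followed by fixed maps, so $X$ still has a triangulation of polynomial size.

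Over $\mathbb F_p$ nothing changes. Over $\mathbb Q$, the relations of $M$ say that a configuration equals $p+1$ times its successor. They are linearly independent, because the eigenvalues of the matrix of a partial function are zero or roots of unity. So over $\mathbb Q$, Lemmas 7.1 and 7.2 hold with $0$ in place of $b$.

The rational and mod $p$ Betti numbers of $\Omega X$ therefore agree below degree $2d$, and differ by $b$ in degree $2d$. Localize at $p$. By universal coefficients, $H_t(\Omega X)$ is free for $t<2d$ and zero for odd $t<2d$. Moreover, $H_{2d}(\Omega X)$ has torsion exactly when $b>0$.

We claim that, for $t\le2d$, the group $H_t(\Omega X)$ is the direct sum of $\pi_t(\Omega X)$ and a free module. Assume this below $t$. Then the homotopy groups of $\Omega X$ below degree $t$ are free and concentrated in even degrees. Choose bases for them. Loop multiplication gives a map $\Pi\to\Omega X$ from a product of spaces $\Omega S^{2i+1}$, one for each basis element of degree $2i$.

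By Serre [Se], $\pi_k(\Omega S^{2i+1})$ vanishes at $p$ for $2i<k\le2p-2$. So the map is an isomorphism on homotopy groups below degree $t$, and $\pi_t\Pi=\pi_{t+1}\Pi=0$. Its composite with the projection to the $(t-1)$st Postnikov section of $\Omega X$ is therefore an isomorphism on homology through degree $t$. The relative Hurewicz theorem now gives a split exact sequence
$$0\to H_t(\Pi)\to H_t(\Omega X)\to\pi_t(\Omega X)\to0.$$
Since $H_t(\Pi)$ is free, this proves the claim.

Hence $\pi_n(X)=\pi_{2d}(\Omega X)$ has an element of order $p$ exactly when the machine accepts. ∎
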